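\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\F}{\mathcal F}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\G}{\mathcal G}
\newcommand{\Pa}{\mathcal P}
\newcommand{\EC}{E_{\mathcal C}}

\title{Stable compactness characterizes the existence\\ of Bayesian equilibria}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The conditional Nash equilibrium theorem of random functional analysis treats players who all observe the same $\sigma$-algebra. We allow each player to observe a different one and determine exactly when equilibria still exist. For any finite number of players with a common prior, every game with compact action spaces and payoffs continuous in the actions has an equilibrium if and only if the players' beliefs form relatively stably compact sets over the $\sigma$-algebra of common knowledge. The theorem contains the Milgrom--Weber existence theorem and extends it to singular priors. It also shows that equilibria can fail to exist when two players observe a Brownian path with independent Brownian noise.
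\end{abstract}

\noindent\textbf{Keywords:} stable compactness, conditional Nash equilibrium, Bayesian game, common knowledge, fixed point theorem

\noindent\textbf{MSC Classification:} 91A27, 47H10, 46H25, 37A30

\section{Introduction}\label{sec.1}

In 1951, Nash \cite{Nash} derived the existence of equilibria in finite games from the Brouwer fixed point theorem. In 1967, Harsanyi \cite{Harsanyi} introduced games in which each player privately observes a type. With finitely many types, existence in his model reduces to Nash's theorem. In 1985, Milgrom and Weber \cite{MW} proved existence for general type spaces, provided the joint law of the types is absolutely continuous with respect to the product of its marginals; see also Balder \cite{Balder}. In 2003, Simon \cite{Simon} constructed a game with no measurable equilibrium. Thus some information structures guarantee equilibria and others do not, and the basic problem is to find the dividing line.

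Recently, Guo, Mu and Tu \cite{GMT} established a random KKM mapping principle and deduced a conditional Nash equilibrium theorem, extending a result of \cite{GWXYC}. In their games one $\sigma$-algebra describes the information of every player, and stable compactness \cite{GMPTY} takes the place of ordinary compactness. We show that this notion gives the dividing line in Harsanyi's model. The following three subsections describe the difficulty, the earlier results and our approach.

\subsection{The challenge due to unequal information}

The strategies of each player form a weakly compact set. Expected payoffs, however, involve products of strategies, and products are not weakly continuous: several players may oscillate together at higher and higher frequencies. If the oscillation is driven by a variable that all players observe, it can be removed by passing to a random subsequence whose index depends on that variable. This is the mechanism behind stable compactness. If the variable is observed by only some players, or is observed with noise, such an index is not available to everyone.

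The failure of continuity does not by itself produce a game without equilibrium. For example, two-person zero-sum games have equilibria on every information structure, since a minimax theorem needs only separate continuity. The main task is to turn an arbitrary failure of compactness into a counterexample.

\subsection{Earlier approaches to existence and nonexistence}

Hellman and Levy \cite{HL} studied purely atomic beliefs. They proved existence when the common knowledge relation is smooth. For each nonsmooth countable relation, they constructed beliefs and payoffs with no equilibrium. Jacobovic, Levy and Solan \cite{JLS} proved existence for finite action sets and nested information. Stinchcombe \cite{Stinchcombe} studied the discontinuities of expected payoffs that arise without absolute continuity.

After Simon's example, Hellman \cite{Hellman} and Simon and Tomkowicz \cite{ST} found games without various kinds of approximate equilibria. All these counterexamples use atomic beliefs and the combinatorics of countable equivalence relations. To our knowledge, no necessary and sufficient condition was known for general information structures, even with two players.

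\subsection{The main contributions of this paper}

Let $\F_1,\ldots,\F_n$ be the players' $\sigma$-algebras and let $\C$ be their intersection. Consider the sets of beliefs
\[
K_i=\Big\{E\Big[\prod_{j\ne i}x_j\,\Big|\,\F_i\Big]\ :\ x_j\text{ is $\F_j$-measurable and }|x_j|\le1\Big\}.
\]
Theorem~\ref{thm.main} states that all games have equilibria if and only if every $K_i$ is relatively stably compact over $\C$. The games are those of Balder's setting, with compact metric action spaces and payoffs continuous in the actions. No assumption is made on the prior or on the number of players.

Sufficiency follows from the conditional Nash equilibrium theorem and the randomized Bolzano--Weierstrass theorem. The main work is necessity. We first show that a game can impose a countable system of equations on the players. Such a system can compute iterated conditional expectations, which converge to the expectation given $\C$ (see \cite{Halperin}, and \cite{Samet} for their role in game theory). There are then two cases.

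If the convergence is uniform, the players can estimate their own correlation to any precision. We make them oscillate together when this correlation is small, and force one player's mean action to be nearly zero when it is large. The second step resembles the example of Khan, Rath and Sun \cite{KRS} for pure strategies.

If the convergence is not uniform, there are nontrivial events that are almost common knowledge. These are analogues of the asymptotically invariant sets of ergodic theory \cite{JS}. We use them to reproduce the obstruction in Tsirelson's equation \cite{Yor}, with a device for eliminating mixed solutions that is modeled on Hellman's example \cite{Hellman}.

Section~\ref{sec.2} gives the definitions and states the results, Section~\ref{sec.3} contains the proofs, and Section~\ref{sec.4} discusses the scope of the theorem.

\section{Preliminaries and main results}\label{sec.2}

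\subsection{Preliminaries}

Throughout, $n\ge2$ and $(\Omega,\F,P)$ is the completion of a standard Borel probability space. Relations between random variables are understood almost surely, and $\|\cdot\|_p$ is the norm of $L^p(P)$.

\subsubsection{Information structures and games}

An \emph{information structure} consists of Borel maps $t_i:\Omega\to T_i$ into Polish spaces, $i=1,\ldots,n$. Let $\F_i$ be generated by $t_i$ and the null sets, and let $\C=\bigcap_i\F_i$ be the $\sigma$-algebra of \emph{common knowledge}. We write
\[
E_i=E[\,\cdot\,|\F_i],\qquad \EC=E[\,\cdot\,|\C],\qquad B_i=\{x\in L^\infty(\F_i):|x|\le1\}.
\]

\begin{definition}
A \emph{game} consists of nonempty compact metric spaces $A_1,\ldots,A_n$ and payoffs $u_i:\Omega\times A\to\mathbb R$, where $A=\prod_jA_j$. Each $u_i$ is measurable in $\omega$, continuous in $a$, and satisfies $E\max_a|u_i(\cdot,a)|<\infty$. A \emph{strategy} of player $i$ is an $\F_i$-measurable map $\sigma_i$ from $\Omega$ to the probability measures on $A_i$. Put
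\[
U_i(\sigma)=E\int_Au_i\,d(\sigma_1\otimes\cdots\otimes\sigma_n).
\]
The profile $\sigma$ is an \emph{equilibrium} if $U_i(\sigma)\ge U_i(\tau_i,\sigma_{-i})$ for every $i$ and every strategy $\tau_i$ of player $i$.
\end{definition}

Equivalently, almost every type of each player uses a best response. The strategies of player $i$ form a compact metrizable set in the weak-star topology of the dual of $L^1(\F_i;C(A_i))$, and $U_i$ is separately continuous in these topologies \cite{Balder}.

\subsubsection{Stable compactness over common knowledge}

Put $\|x\|_\C=(\EC x^2)^{1/2}$. The random variables with $\|x\|_\C<\infty$ form a random normed module with base $(\Omega,\C,P)$. A subset $K$ is \emph{$\sigma$-stable} if $\sum_m1_{C_m}w^m\in K$ whenever $w^m\in K$ and $(C_m)$ is a countable partition of $\Omega$ into sets of $\C$.

We denote essential suprema by $\bigvee$. If $K$ is $\sigma$-stable and $\phi:K\to L^0(\C)$ is bounded and commutes with these concatenations, then
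\begin{equation}\label{eq.sup}
\text{for every }\eta>0\text{ there is }w\in K\text{ with }\phi(w)\ge\textstyle\bigvee\phi(K)-\eta .
\end{equation}
Indeed, the essential supremum is the supremum of a countable subfamily, whose members can be concatenated.

A \emph{random subsequence} of $(w^m)$ is a sequence $w^{m_l}=\sum_m1_{\{m_l=m\}}w^m$, where $m_1<m_2<\cdots$ are $\C$-measurable with values in $\mathbb N$. We use two known results.

\begin{proposition}[\cite{KS}]\label{prop.BW}
Every sequence of $\C$-measurable maps into $[-1,1]^{\mathbb N}$ has an almost surely convergent random subsequence.
\end{proposition}

The statement in \cite{KS} concerns finitely many coordinates, and this version follows by diagonalization. The second result is a special case of the conditional Nash equilibrium theorem.

\begin{proposition}[{\cite[Subsection 2.5]{GMT}}]\label{prop.Nash}
Let $X_i$ be the set of $\C$-measurable maps into a finite product of finite-dimensional simplices. Let $V_i:\prod_jX_j\to L^0(\C)$ be given by a polynomial with coefficients in $L^0(\C)$ that is affine in each player's variable. Then there is $p\in\prod_jX_j$ with $V_i(p)\ge V_i(p_i',p_{-i})$ for all $i$ and all $p_i'\in X_i$.
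\end{proposition}

The set of beliefs
\[
K_i=\Big\{E_i\Big[\prod_{j\ne i}x_j\Big]:x_j\in B_j\Big\}\subseteq B_i
\]
is $\sigma$-stable, because $\C\subseteq\F_j$ for all $j$.

\begin{definition}\label{defn.sc}
The information structure is \emph{stably compact} if, for every $i$, every sequence in $K_i$ has a random subsequence that converges in $L^2(P)$.
\end{definition}

For $\sigma$-stable subsets of a random normed module, stable compactness is equivalent to random sequential compactness \cite[Theorem 2.50]{GMPTY}. Definition~\ref{defn.sc} therefore says that each $K_i$ has stably compact closure. We use only the sequential form. When $\C$ is trivial, it says that each $K_i$ is relatively compact in $L^2(P)$.

\subsection{The characterization theorem}\label{sec.2.2}

Our theorem also characterizes the solvability of the following fixed point problems.

\begin{definition}\label{defn.system}
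An \emph{expectation system} has countably many unknowns, each owned by one player. Each unknown $x_\alpha$, with owner $i$, has one equation of one of two kinds.
\begin{itemize}
\item[(R)] $x_\alpha=E_i[g\,x_{\beta_1}\cdots x_{\beta_m}]$. Here $g$ is a random variable with $|g|\le1$, and $x_{\beta_1},\ldots,x_{\beta_m}$ are owned by distinct players other than $i$. Such an unknown is called a \emph{reading}.
\item[(L)] $x_\alpha=\Phi(\omega,\mathbf r)+\Psi(\omega,\mathbf r)\,x_\beta$. Here $\mathbf r$ is a finite list of readings owned by $i$, and $x_\beta$ is owned by $i$. The functions $\Phi,\Psi$ are $\F_i$-measurable in $\omega$, continuous in $\mathbf r$, and satisfy $|\Phi|+|\Psi|\le1$.
\end{itemize}
A \emph{solution} assigns an element of $B_i$ to each unknown owned by $i$ so that all the equations hold.
\end{definition}

\begin{theorem}\label{thm.main}
For every information structure the following statements are equivalent.
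\begin{itemize}
\item[(1)] The information structure is stably compact.
\item[(2)] Every game has an equilibrium.
\item[(3)] Every game with bounded payoffs and $A_1=\cdots=A_n=[0,1]$ has an equilibrium.
\item[(4)] Every expectation system has a solution.
\end{itemize}
\end{theorem}

\subsection{Consequences for particular information structures}\label{sec.2.3}

Let $\mu$ be the law of $(t_1,\ldots,t_n)$. For a $\sigma$-algebra $\D\subseteq\C$, let $\mu_\D$ be the conditional product law, defined by
\[
\int g_1\otimes\cdots\otimes g_n\,d\mu_\D=E\prod_jE[g_j(t_j)|\D].
\]

\begin{corollary}\label{cor.ac}
If $\mu\ll\mu_\D$ for some $\D\subseteq\C$, then every game has an equilibrium.
\end{corollary}

For trivial $\D$ this is the theorem of Milgrom--Weber and Balder. For $\D=\C$ it covers types that take countably many values given $\C$, which is the almost sure form of the smooth case in \cite{HL}. The next result shows that absolute continuity is not necessary.

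\begin{corollary}\label{cor.gauss}
Let $n=2$, $t_1=(\xi_k)_{k\ge1}$ and $t_2=(\eta_k)_{k\ge1}$. Suppose that the pairs $(\xi_k,\eta_k)$ are independent and Gaussian, with standard normal marginals and correlations $\rho_k\in[0,1)$. Then every game has an equilibrium if and only if $\rho_k\to0$.
\end{corollary}

By Kakutani's dichotomy for product measures, the Milgrom--Weber condition holds here exactly when $\sum\rho_k^2<\infty$. For an example of nonexistence, let $W,W^1,W^2$ be independent Brownian motions on $[0,1]$ and let player $i$ observe $W+W^i$. Expansion in an orthonormal basis gives $\rho_k=1/2$ for all $k$. Hence conditional independence of the signals given the state does not guarantee an equilibrium.

\begin{corollary}\label{cor.nested}
Let $n=3$, let $t_1=t_2$ be uniform on $[0,1]$, and let $t_3$ be constant. Then some game with bounded payoffs and actions in $[0,1]$ has no equilibrium.
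\end{corollary}

This information is nested, so by \cite{JLS} all games with finite action sets and bounded payoffs have equilibria. Thus that theorem does not extend to compact action sets. It also follows that $[0,1]$ cannot be replaced by finite sets in Theorem~\ref{thm.main}(3).

\section{Proofs}\label{sec.3}

For each $i$, fix an increasing sequence of finite Borel partitions of $T_i$ that generates its Borel sets, and let $\Pa_i^k$ be their inverse images under $t_i$. Let $\Pi_i^k$ be the conditional expectation given $\C\vee\Pa_i^k$. Then $\Pi_i^kx\to x$ in $L^2$ for $x\in B_i$, and
\begin{equation}\label{eq.Pi}
\Pi_i^kx=\sum_{G\in\Pa_i^k}1_G\frac{\EC[1_Gx]}{\EC1_G},\qquad
\EC|\Pi_i^kx|=\sum_{G\in\Pa_i^k}|\EC[1_Gx]|,
\end{equation}
with the convention $0/0=0$.

\subsection{Proof of the implication (1)$\Rightarrow$(2)}\label{sec.3.1}

Put $\beta_i^k=\bigvee\{\|w-\Pi_i^kw\|_\C:w\in K_i\}$. These random variables are bounded and decrease in $k$.

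\begin{lemma}\label{lem.alt}
The information structure is stably compact if and only if $\beta_i^k\to0$ for every $i$. If it is not stably compact, there are a player $i$, a number $c>0$, a set $H\in\C$ with $P(H)>0$, and functions $z_j^k\in B_j$ such that for all $k$
\begin{equation}\label{eq.carrier}
\Pi_i^kz_i^k=0,\qquad \EC\prod_{j=1}^nz_j^k\ge c\quad\text{on }H.
\end{equation}
\end{lemma}

\begin{proof}
Suppose $\beta_i^k\to0$ and let $w^m\in K_i$. By Proposition~\ref{prop.BW}, choose a random subsequence along which $\EC[1_Gw^m]$ converges for all $G\in\bigcup_k\Pa_i^k$. By \eqref{eq.Pi} and bounded convergence, $(\Pi_i^kw^{m_l})_l$ converges in $L^2$ for each $k$. Since $w^{m_l}\in K_i$, we have $\|w^{m_l}-\Pi_i^kw^{m_l}\|_2\le\|\beta_i^k\|_2$. Hence $(w^{m_l})$ is Cauchy in $L^2$.

Now suppose that $H=\{\lim_k\beta_i^k>2a\}$ has positive probability for some $i$ and some $a>0$. By \eqref{eq.sup}, there are $w^k=E_i\prod_{j\ne i}z_j^k\in K_i$ with $\|w^k-\Pi_i^kw^k\|_\C\ge a$ on $H$. If a random subsequence $w^{k_l}$ converged to $w$ in $L^2$, then, since $k_l\ge l$,
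\[
aP(H)^{1/2}\le\|w^{k_l}-\Pi_i^{k_l}w^{k_l}\|_2\le\|w^{k_l}-w\|_2+\|w-\Pi_i^lw\|_2\longrightarrow0 .
\]
So the structure is not stably compact. Put $z_i^k=\frac12(w^k-\Pi_i^kw^k)$. Then $\Pi_i^kz_i^k=0$ and
\[
\EC\prod_jz_j^k=\EC[z_i^kw^k]=\tfrac12\|w^k-\Pi_i^kw^k\|_\C^2\ge a^2/2\quad\text{on }H.\qedhere
\]
\end{proof}

\begin{proof}[Proof of (1)$\Rightarrow$(2)]
\textbf{Step 1. Joint continuity.} Let $x_j^l,x_j\in B_j$ satisfy $\Pi_j^kx_j^l\to\Pi_j^kx_j$ in $L^1$ as $l\to\infty$, for all $j,k$. We claim that
\begin{equation}\label{eq.joint}
E\Big[g\prod_jx_j^l\Big]\longrightarrow E\Big[g\prod_jx_j\Big]\qquad\text{for every }g\in L^1(P).
\end{equation}
We may condition $g$ on $\bigvee_j\F_j$. By density, it then suffices to treat $g=\prod_j1_{G_j}$ with $G_j\in\Pa_j^m$. Multiplication by $1_{G_j}$ preserves the hypothesis, so we may take $g=1$.

Changing one factor at a time writes the difference in \eqref{eq.joint} as a sum of $n$ terms $E[(x_i^l-x_i)w^l]$ with $w^l\in K_i$. For every $k$,
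\[
|E[(x_i^l-x_i)w^l]|\le\|\Pi_i^k(x_i^l-x_i)\|_1+2E\beta_i^k .
\]
Letting $l\to\infty$ and then $k\to\infty$ proves the claim.

For strategies, write $\sigma_j^l\rightsquigarrow\sigma_j$ if $\Pi_j^k\int\varphi\,d\sigma_j^l\to\Pi_j^k\int\varphi\,d\sigma_j$ in $L^1$ for all $k$ and all $\varphi\in C(A_j)$. Finite sums of functions $g(\omega)\prod_j\varphi_j(a_j)$ are dense in $L^1(P;C(A))$. Therefore \eqref{eq.joint} shows that $U_i(\sigma^l)\to U_i(\sigma)$ whenever $\sigma_j^l\rightsquigarrow\sigma_j$ for all $j$.

\textbf{Step 2. Restricted games.} Choose increasing finite sets $A_i^k$ with dense union in $A_i$. Let $X_i^k$ consist of the strategies $\sum_{G\in\Pa_i^k}1_Gp_G$, where each $p_G$ is a $\C$-measurable probability vector on $A_i^k$. The conditional payoffs
\[
V_i(\sigma)=\EC\int u_i\,d(\sigma_1\otimes\cdots\otimes\sigma_n)
\]
are affine in each player's vector $(p_G)$ and have $\C$-measurable coefficients. Proposition~\ref{prop.Nash} gives $\sigma^k\in\prod_iX_i^k$ with
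\begin{equation}\label{eq.restricted}
V_i(\sigma^k)\ge V_i(\tau_i,\sigma_{-i}^k)\qquad\text{for all }i\text{ and }\tau_i\in X_i^k.
\end{equation}

\textbf{Step 3. Passage to the limit.} Choose a random subsequence along which $\EC[1_G\int\varphi\,d\sigma_i^k]$ converges for all $i$, all $G\in\bigcup_m\Pa_i^m$, and all $\varphi$ in a countable dense subset of $C(A_i)$. Since $k_l$ is $\C$-measurable, $\hat\sigma^l=\sigma^{k_l}$ is a strategy profile. Pass to an ordinary subsequence that converges weak-star to a profile $\sigma$.

Testing against sets of $\C$ identifies the almost sure limits above as $\EC[1_G\int\varphi\,d\sigma_i]$. By \eqref{eq.Pi}, $\hat\sigma_i^l\rightsquigarrow\sigma_i$ for all $i$.

Let $\tau_i\in X_i^m$. For $l\ge m$ we have $k_l\ge m$, so \eqref{eq.restricted} gives $U_i(\hat\sigma^l)\ge U_i(\tau_i,\hat\sigma^l_{-i})$. By Step 1, $U_i(\sigma)\ge U_i(\tau_i,\sigma_{-i})$. Finally, $\bigcup_mX_i^m$ is weak-star dense in the strategies of $i$: push a strategy to a nearest point of $A_i^m$ and then condition on $\Pa_i^m$. Separate continuity shows that $\sigma$ is an equilibrium.
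\end{proof}

\subsection{Proof of the implication (3)$\Rightarrow$(4)}\label{sec.3.2}

\begin{proof}
Fix an expectation system and positive weights $c_\alpha$ with $\sum_\alpha c_\alpha\le1$. Let $A_i$ be the product of one copy of $[-1,1]$ for each unknown owned by $i$. Define
\[
u_i(\omega,a)=-\sum_{\alpha\text{ owned by }i}c_\alpha\big(a_\alpha-h_\alpha(\omega,a)\big)^2 .
\]
Here $h_\alpha=g\,a_{\beta_1}\cdots a_{\beta_m}$ for an equation (R). For an equation (L), $h_\alpha$ is its right-hand side evaluated at $a$. These payoffs are bounded and continuous in $a$.

Each $A_i$ is a cube of finite or countable dimension, so there is a continuous surjection $[0,1]\to A_i$. It has a Borel right inverse, given by the least preimage. Compose the payoffs with these surjections and apply (3). The image $\sigma$ of the resulting equilibrium is a profile against which no pure strategy is a profitable deviation.

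Put $x_\alpha=\int a_\alpha\,d\sigma_i$, where $i$ owns $\alpha$. For a reading put $m_\alpha=E_i[g\,x_{\beta_1}\cdots x_{\beta_m}]$. The unknowns in this product have distinct owners other than $i$. Expanding the squares therefore gives, for every strategy $\tau_i$,
\[
U_i(\tau_i,\sigma_{-i})=\mathrm{const}-E\int L_i\,d\tau_i,
\qquad
L_i=\sum_{\rm(R)}c_\alpha(a_\alpha-m_\alpha)^2+\sum_{\rm(L)}c_\alpha(a_\alpha-h_\alpha)^2 .
\]
The sums run over the unknowns owned by $i$, and the constant does not depend on $\tau_i$.

Let $0<\lambda<1$. Set $a_\alpha=m_\alpha$ for each reading, and determine the other coordinates from
\[
a_\alpha=\Phi_\alpha(\omega,\mathbf m)+\lambda\Psi_\alpha(\omega,\mathbf m)\,a_\beta ,
\]
where $\mathbf m$ lists the relevant values $m_{\alpha'}$. These equations define a contraction of a cube in the supremum norm, so iteration gives an $\F_i$-measurable solution. This pure strategy has $L_i\le(1-\lambda)^2$. Letting $\lambda\to1$ yields $E\int L_i\,d\sigma_i=0$.

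Thus, almost surely, $\sigma_i$ is concentrated on actions with $a_\alpha=m_\alpha$ for all readings and $a_\alpha=\Phi_\alpha(\omega,\mathbf m)+\Psi_\alpha(\omega,\mathbf m)a_\beta$ for all other unknowns. Integrating these affine identities against $\sigma_i$ shows that $(x_\alpha)$ solves the system.
\end{proof}

\subsection{Proof of the implication (4)$\Rightarrow$(1)}\label{sec.3.3}

Assume that the structure is not stably compact. Relabel the players so that \eqref{eq.carrier} holds with $i=1$. We construct an expectation system without a solution.

Put $R=E_n\cdots E_2E_1$ and
\[
Q=R^*R=E_1E_2\cdots E_n\cdots E_2E_1 .
\]
This is a self-adjoint Markov operator on $L^2(P)$ with spectrum in $[0,1]$, and it commutes with multiplication by bounded $\C$-measurable functions. If $Qr=r$, then $\|Rr\|_2=\|r\|_2$, which forces $E_jr=r$ for all $j$. So the fixed space of $Q$ is $L^2(\C)$, and the spectral theorem gives
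\begin{equation}\label{eq.ergodic}
Q^Nr\longrightarrow\EC r\quad\text{in }L^2\text{ for every }r\in L^2(P).
\end{equation}

These iterates can be used in an expectation system. If $x$ is owned by player $1$ and $g\in B_1$, a finite chain of equations (R) makes $E_jQ^N(gx)$ a reading owned by $j$, for any $j$ and $N\ge1$. The same holds for $E_jQ^N(x_1\cdots x_n)$ when $x_i$ is owned by $i$. Indeed, $Q=QE_1$, and $E_1[x_1\cdots x_n]=x_1E_1[x_2\cdots x_n]$ is given by one equation (R) and one equation (L). We add these auxiliary unknowns without further comment.

The bounded random variables
\[
\gamma_N=\bigvee\{\|Q^Nr-\EC r\|_\C:r\in B_1\}
\]
decrease in $N$. Propositions~\ref{prop.mixing} and \ref{prop.nonmixing} cover the two possibilities for their limit.

\subsubsection{Uniform convergence of iterated expectations}

\begin{proposition}\label{prop.mixing}
If \eqref{eq.carrier} holds with $i=1$ and $\gamma_N\to0$ almost surely, then some expectation system has no solution.
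\end{proposition}

\begin{proof}
\textbf{Step 1. Two functionals.} We use pairs $y_j=(y_j(0),y_j(1))\in B_j\times B_j$ and write $[y_j]=\EC(|y_j(0)|+|y_j(1)|)$. For a profile $y=(y_1,\ldots,y_n)$ put
\[
e(y)=\sum_{h=0}^1\EC\prod_{j=1}^ny_j(h),\qquad
\ell_k(y_1)=\sum_{h=0}^1\sum_{G\in\Pa_1^k}|\EC[1_Gy_1(h)]| .
\]
Then
\begin{equation}\label{eq.energy}
|e(y)|\le[y_1],\qquad |e(y)-e(y')|\le\sum_j[y_j-y_j'].
\end{equation}
By \eqref{eq.Pi}, $\ell_k(y_1)=[\Pi_1^ky_1]$. So $\ell_k$ is an $L^0(\C)$-seminorm, and $\ell_k(y_1)$ increases to $[y_1]$ as $k\to\infty$.

Let $\zeta_j^k$ be the pair whose coordinate $k\bmod2$ is $z_j^k$ and whose other coordinate is $0$. Put $\kappa=2^{-n}c$. By \eqref{eq.carrier},
\begin{equation}\label{eq.high}
\ell_k(\zeta_1^m)=0\qquad\text{for }m\ge k.
\end{equation}
Consecutive pairs use different coordinates. Hence, for every $\C$-measurable $\lambda$ with values in $[0,1]$,
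\begin{equation}\label{eq.ray}
e\big((1-\lambda)\zeta^m+\lambda\zeta^{m+1}\big)\ge c\big((1-\lambda)^n+\lambda^n\big)\ge2\kappa\quad\text{on }H.
\end{equation}

\textbf{Step 2. The system.} Put $\varepsilon=\kappa/(2n)$, $\delta_k=2^{-k}\varepsilon$ and $\theta_k=\kappa(1-1/k)$. Choose Lipschitz functions $S_k,Z_k:\mathbb R\to[0,1]$ with
\[
S_k(t)=\begin{cases}0,&t\le\theta_k,\\1,&t\ge\theta_{k+1},\end{cases}
\qquad
Z_k(t)=\begin{cases}1,&t\le\delta_k,\\0,&t\ge2\delta_k.\end{cases}
\]
Player $j$ owns pairs of unknowns $y_j^k$, $k\ge1$, with equations
\begin{equation}\label{eq.system1}
y_j^k=(1-\hat s_j^k)\,\zeta_j^k+\hat s_j^k\hat\chi_j^k\,y_j^{k+1}.
\end{equation}
Here $\hat\chi_j^k=1$ for $j\ge2$, and
\[
\hat s_j^k=S_k\Big(\sum_hE_jQ^{N_k}\prod_iy_i^1(h)\Big),\qquad
\hat\chi_1^k=Z_k\Big(\sum_h\sum_{G\in\Pa_1^k}\big|Q^{N_k}(1_Gy_1^{k+1}(h))\big|\Big).
\]
The integers $N_k$ will be chosen shortly. Each coordinate of \eqref{eq.system1} is of type (L).

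Consider any solution. Write $e=e(y^1)$ and define the $\C$-measurable variables
\[
s_k=S_k(e),\qquad \chi_1^k=Z_k(\ell_k(y_1^{k+1})),\qquad \chi_j^k=1\quad(j\ge2).
\]
In $L^1$, the argument of $S_k$ in $\hat s_j^k$ differs from $e$ by at most $2E\gamma_{N_k}$. The argument of $Z_k$ in $\hat\chi_1^k$ differs from $\ell_k(y_1^{k+1})$ by at most $2|\Pa_1^k|E\gamma_{N_k}$. Consequently
\begin{equation}\label{eq.ideal}
y_j^k=(1-s_k)\zeta_j^k+s_k\chi_j^k\,y_j^{k+1}+r_j^k,\qquad E[r_j^k]\le M_kE\gamma_{N_k},
\end{equation}
where $E[r_j^k]$ is the mean of the random variable $[r_j^k]$, and $M_k$ depends neither on the solution nor on the integers $N_l$.

Choose $N_k$ so that $M_kE\gamma_{N_k}\le2^{-k}\delta_kP(H)/(2n)$. By Markov's inequality, the set
\[
H'=H\cap\{[r_j^k]\le\delta_k\text{ for all }j,k\}\in\C
\]
has probability at least $P(H)/2$. We show that its parts $\{e<\kappa\}$ and $\{e\ge\kappa\}$ are both null.

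\textbf{Step 3. The part of $H'$ where $e<\kappa$.} Let $m\ge1$ be the least integer with $e\le\theta_{m+1}$. It is $\C$-measurable, so we may work on a set where it is constant. There $s_{m+1}=0$, and $s_k=1$ for $k<m$. Put $v=(1-s_m)\zeta^m+s_m\zeta^{m+1}$.

By \eqref{eq.ideal}, $[y_j^{m+1}-\zeta_j^{m+1}]\le\delta_{m+1}$. Then \eqref{eq.high} gives $\chi_1^m=1$, and so
\[
[y_j^m-v_j]\le\delta_m+\delta_{m+1}\le\delta_{m-1}.
\]
Suppose that $1\le k<m$ and $[y_j^{k+1}-v_j]\le\delta_k$ for all $j$. Since $\ell_k(v_1)=0$, we again have $\chi_1^k=1$. Hence $[y_j^k-v_j]\le2\delta_k=\delta_{k-1}$. By downward induction, $[y_j^1-v_j]\le\varepsilon$ for all $j$. Now \eqref{eq.energy} and \eqref{eq.ray} give $e\ge2\kappa-n\varepsilon>\kappa$, a contradiction.

\textbf{Step 4. The part of $H'$ where $e\ge\kappa$.} Here $s_k=1$ for all $k$. Iterating \eqref{eq.ideal} gives
\[
\big[y_1^1-\chi_1^1\cdots\chi_1^k\,y_1^{k+1}\big]\le\delta_1+\cdots+\delta_k\le\varepsilon .
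\]
By the choice of $Z_k$, we have $\chi_1^k\ell_k(y_1^{k+1})\le2\delta_k$. Therefore $\ell_k(y_1^1)\le2\delta_k+\varepsilon$. Letting $k\to\infty$ gives $[y_1^1]\le\varepsilon$. By \eqref{eq.energy}, $e\le\varepsilon<\kappa$, again a contradiction.
\end{proof}

\subsubsection{Events that are almost common knowledge}

Each $E_j$ is given by a regular conditional probability, so $Q$ is given by a Markov kernel. Hence there is a symmetric probability $\nu$ on $\Omega\times\Omega$, with both marginals $P$, such that $\int f(\omega)g(\omega')\,d\nu=E[fQg]$. For bounded $w$ put
\[
d(w)=\int|w(\omega)-w(\omega')|\,d\nu .
\]
Bounded $\C$-measurable functions have $d=0$.

\begin{lemma}\label{lem.d}
Let $|w|,|w'|\le1$.
\begin{itemize}
\item[(a)] $d(ww')\le d(w)+d(w')$, and $d(\phi(w))\le L\,d(w)$ if $\phi$ is $L$-Lipschitz.
\item[(b)] $\|w-Q^Nw\|_1\le N\,d(w)$ and $d(Q^Nw)\le N^{-1/2}$.
\item[(c)] For each finite measurable partition $\G$ and each $\eta>0$ there is $\delta>0$, independent of $w$, such that $d(w)\le\delta$ implies $\|E[w|\C\vee\G]-\EC w\|_1\le\eta$.
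\end{itemize}
\end{lemma}

\begin{proof}
Part (a) is immediate. The first inequality in (b) follows from $\|w-Qw\|_1\le d(w)$ by telescoping. For the second, put $v=Q^Nw$. The Cauchy--Schwarz inequality and the spectral theorem give
\[
d(v)^2\le2E[v(v-Qv)]\le2\max_{0\le\lambda\le1}\lambda^{2N}(1-\lambda)\le1/N .
\]
The norm in (c) equals $\sum_{G\in\G}\|\EC[1_G(w-\EC w)]\|_1$. Since $Q$ is self-adjoint and commutes with $\C$-measurable multipliers,
\[
\EC[1_G(w-\EC w)]=\EC[1_G(w-Q^Nw)]+\EC[(Q^N1_G-\EC1_G)w].
\]
So this norm is at most $Nd(w)+\sum_G\|Q^N1_G-\EC1_G\|_1$. Choose first $N$, using \eqref{eq.ergodic}, and then $\delta$.
\end{proof}

\begin{lemma}\label{lem.signs}
Suppose $P(\lim_N\gamma_N>0)>0$. Then there are $q>0$ and $J\in\C$ with $P(J)>0$ having the following property. For every $\delta>0$ there is an $\F_1$-measurable $b$ with values in $\{-1,1\}$ such that
\[
d(b)\le\delta,\qquad q\le P(b=1|\C)\le1-q\quad\text{on }J.
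\]
\end{lemma}

\begin{proof}
Choose $a>0$ such that $J=\{\lim_N\gamma_N>2a\}$ has positive probability. Given $N$, \eqref{eq.sup} provides $r\in B_1$ such that $w=Q^Nr-\EC r$ satisfies $\|w\|_\C\ge a$ on $J$. Moreover, $|w|\le2$, $\EC w=0$ and $d(w)\le N^{-1/2}$.

On $J$ we have $\EC w^+=\EC w^-\ge a^2/4$. Hence, for every $\theta\in[0,a^2/8]$, both $P(w>\theta|\C)$ and $P(w\le\theta|\C)$ are at least $q=a^2/16$ on $J$. Since $\int_{\mathbb R}d(1_{\{w>\theta\}})\,d\theta=d(w)$, some such $\theta$ satisfies $d(1_{\{w>\theta\}})\le8a^{-2}N^{-1/2}$. Take $b=2\cdot1_{\{w>\theta\}}-1$ with $N$ large.
\end{proof}

\begin{proposition}\label{prop.nonmixing}
If $P(\lim_N\gamma_N>0)>0$, then some expectation system has no solution.
\end{proposition}

\begin{proof}
\textbf{Step 1. The system.} Take $q$ and $J$ from Lemma~\ref{lem.signs}, and put $\varepsilon=q^2P(J)/2$. We choose $\delta_k$, $b_k$ and $N_k$ recursively, in this order. Let $\G_k$ be the finite partition generated by $\Pa_1^k$ and $b_1,\ldots,b_{k-1}$.
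\begin{itemize}
\item[(i)] Choose $\delta_k>0$ so that the conclusion of Lemma~\ref{lem.d}(c) holds for $\G_k$ and $\eta=1/k$ whenever $d(w)\le4\delta_k$. For $k\ge2$ require also $8\cdot4^{k-1}N_{k-1}\delta_k\le2^{-(k-1)}\varepsilon$.
\item[(ii)] Choose $b_k$ by Lemma~\ref{lem.signs} with $d(b_k)\le\delta_k$.
\item[(iii)] Choose $N_k\ge\delta_k^{-2}$ so that the conclusion of Lemma~\ref{lem.d}(c) holds for the partition generated by $b_k$ and $\eta=1/k$ whenever $d(w)\le2N_k^{-1/2}$.
\end{itemize}
For $t\in[-1,1]$ put $f(t)=\max\{4t-3,-1\}$. This function is $4$-Lipschitz, fixes $\pm1$, and equals $-1$ on $[-1,\frac12]$. Player $1$ owns unknowns $y_k$, $k\ge1$, with equations
\begin{equation}\label{eq.system2}
y_k=f(b_k\bar y_k),\qquad \bar y_k=Q^{N_k}y_{k+1}.
\end{equation}
Suppose that this system has a solution.

Let $\psi$ equal $1$ on $[-1,0]$ and $0$ on $[\frac12,1]$, and be affine in between. Put $g_k=\psi(b_k\bar y_k)$. By Lemma~\ref{lem.d},
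\begin{equation}\label{eq.small}
d(\bar y_k)\le N_k^{-1/2}\le\delta_k,\qquad d(y_k)\le8\delta_k,\qquad d(g_k)\le4\delta_k .
\end{equation}

\textbf{Step 2. The value of $y_1$ where $g_k>0$.} Define random maps by $F_0(t)=t$ and $F_k(t)=F_{k-1}(f(b_kt))$. Then $F_k$ is $4^k$-Lipschitz and $F_k(\pm1)=\pm\pi_k$, where $\pi_k=b_1\cdots b_k$ and $\pi_0=1$. By \eqref{eq.system2}, $F_{k-1}(y_k)=F_k(\bar y_k)$. Lemma~\ref{lem.d}(b), \eqref{eq.small} and (i) give
\[
\|F_{k-1}(y_k)-F_k(y_{k+1})\|_1\le4^kN_k\,d(y_{k+1})\le2^{-k}\varepsilon .
\]
Summing, we obtain $\|y_1-F_{k-1}(y_k)\|_1\le\varepsilon$ for every $k$. Where $g_k>0$ we have $y_k=-1$. Therefore
\begin{equation}\label{eq.weighted}
E\big[g_k\,|y_1+\pi_{k-1}|\big]\le\varepsilon .
\end{equation}

\textbf{Step 3. Removing the weight $g_k$.} We have
\[
g_k=1_{\{b_k=1\}}\psi(\bar y_k)+1_{\{b_k=-1\}}\psi(-\bar y_k).
\]
Apply (iii) to $\psi(\bar y_k)$ and $\psi(-\bar y_k)$. It shows that $\EC g_k$ is within $2/k$ in $L^1$ of
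\[
P(b_k=1|\C)\,\EC\psi(\bar y_k)+P(b_k=-1|\C)\,\EC\psi(-\bar y_k).
\]
This expression is at least $q1_J$, because $\psi(t)+\psi(-t)\ge1$. By (i) and \eqref{eq.small}, it follows that
\[
E[g_k|\C\vee\G_k]\ge q1_J-\vartheta_k\qquad\text{with }\|\vartheta_k\|_1\le3/k .
\]
The function $|\Pi_1^ky_1+\pi_{k-1}|$ is $\C\vee\G_k$-measurable and bounded by $2$. Also $\Pi_1^ky_1\to y_1$ in $L^1$. Thus \eqref{eq.weighted} yields
\[
q\,E\big[1_J|y_1+\pi_{k-1}|\big]\le\varepsilon+o(1)\qquad(k\to\infty).
\]
Using this for two consecutive indices, we obtain
\[
E\big[1_J|\pi_k-\pi_{k-1}|\big]\le2\varepsilon/q+o(1)=qP(J)+o(1).
\]
But $|\pi_k-\pi_{k-1}|=2\cdot1_{\{b_k=-1\}}$, so the left-hand side is at least $2qP(J)$. This is a contradiction.
\end{proof}

Propositions~\ref{prop.mixing} and \ref{prop.nonmixing} prove (4)$\Rightarrow$(1). Since (2)$\Rightarrow$(3) is trivial, the proof of Theorem~\ref{thm.main} is complete.\qed

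\subsection{Proofs of the results in Subsection~\ref{sec.2.3}}\label{sec.3.4}

\begin{proof}[Proof of Corollary~\ref{cor.ac}]
Suppose the structure is not stably compact, and take $z_j^k$ as in \eqref{eq.carrier}. Replace $z_i^k$ by $1_Hz_i^k$ and regard each $z_j^k$ as a Borel function of $t_j$ bounded by $1$. Then $\Pi_i^kz_i^k=0$ and
\[
\int z_1^k\otimes\cdots\otimes z_n^k\,d\mu\ge cP(H).
\]
Approximate $d\mu/d\mu_\D$ in $L^1(\mu_\D)$, within $cP(H)/2$, by a linear combination of products $1_{G_1}\otimes\cdots\otimes1_{G_n}$ of cells of the $m$-th partitions. For $k\ge m$ we have $E[1_{G_i}z_i^k|\D]=0$. So each such product, multiplied by $z_1^k\otimes\cdots\otimes z_n^k$, has $\mu_\D$-integral zero. The displayed integral is then at most $cP(H)/2$, a contradiction. Now apply Theorem~\ref{thm.main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor.gauss}]
In the Hermite bases, $E_1:L^2(\F_2)\to L^2(\F_1)$ is diagonal. Its entries are $\prod_k\rho_k^{m_k}$, indexed by finitely supported sequences $(m_k)$ of nonnegative integers. All entries except that of the constants are less than $1$, so $\C$ is trivial.

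If $\rho_k\to0$, only finitely many entries exceed any given positive number. Then this operator and its adjoint are compact, and so $K_1$ and $K_2$ are relatively compact. Otherwise, consider the functions $w_k=E_1\operatorname{sgn}\eta_k\in K_1$. They are orthogonal and satisfy
\[
\|w_k\|_2\ge E[\xi_kw_k]=\sqrt{2/\pi}\,\rho_k ,
\]
so $K_1$ is not relatively compact. Now apply Theorem~\ref{thm.main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor.nested}]
Here $\C$ is trivial, and $K_1=B_2$ contains the Rademacher functions. So $K_1$ is not relatively compact, and Theorem~\ref{thm.main} applies.
\end{proof}

\section{Concluding remark}\label{sec.4}

The proofs establish the cycle
\[
\begin{array}{ccc}
\text{stable compactness of beliefs}&\Longrightarrow&\text{equilibria in all games}\\[2pt]
\Uparrow&&\Downarrow\\[2pt]
\text{solvability of all expectation systems}&\Longleftarrow&\text{equilibria in all games on }[0,1]^n.
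\end{array}
\]
By Step 1 of Subsection~\ref{sec.3.1}, stable compactness makes expected payoffs jointly continuous for conditional weak convergence. The theorem therefore says that equilibria exist for all games only when the conditional fixed point method already produces them.

The counterexamples do not depend on irregular payoffs. Let two players observe sequences of fair signs, where the pairs of signs are independent and have a fixed correlation $\rho\in(0,1)$. Then $\C$ is trivial and $\gamma_N\le\rho^{2N}$. In Proposition~\ref{prop.mixing} we may take $\Pa_j^k$ to be generated by the first $k$ signs, and $z_j^k$ to be the next sign. All coefficients in \eqref{eq.system1} are then continuous functions of the types. This gives a game without equilibrium whose type and action spaces are compact and whose payoffs are jointly continuous.

Two questions are not settled here. The first is to characterize the information structures on which all games with \emph{finite} action sets have equilibria. By Corollary~\ref{cor.nested} and \cite{JLS}, this class is strictly larger for three players, and we do not know whether it is larger for two. The second is to characterize the structures on which approximate equilibria always exist.

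\end{document}
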